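\documentclass{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bH}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}\,}
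\newcommand{\pair}[1]{\langle #1\rangle}

\title{Orthogonality relations for spherical characters of tempered representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every Galois pair over a $p$-adic field, we prove explicit orthogonality relations on the elliptic set for the spherical characters of tempered representations. We also prove that the resulting orthogonal system is complete.
\end{abstract}

\section{Main result}

Let $F$ be a finite extension of $\mathbb Q_p$, where $p$ is any prime, and let $E/F$ be a quadratic extension with nontrivial automorphism $\theta$. Let $\bH$ be a connected reductive $F$-group and $A$ the maximal split torus in its center. We consider the Galois pair
$$G=\bH(E)/A(F),\qquad H=\bH(F)/A(F),$$
with fixed Haar measures. For a unitary representation $\pi$ of $G$ of finite length, put $\cM(\pi)=\mathrm{Hom}_H(\pi,\mathbb C)$. The \emph{spherical character} of $e=\ell_1\otimes\bar\ell_2\in\cM(\pi)\otimes\overline{\cM(\pi)}$ is
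$$\Phi_e(f)=\sum_v\ell_1(\pi(f)v)\overline{\ell_2(v)},\qquad f\in C_c^\infty(G),$$
where $v$ runs over an orthonormal basis. We extend this definition linearly in $e$.

Put $\gamma(g)=g^{-1}\theta(g)$ and $\Delta(g)=|D(\gamma(g))|_F$, where $D$ is the Weyl discriminant of $\bH$. We call $g$ \emph{regular} if $\Delta(g)\neq0$, and \emph{elliptic} if in addition the connected centralizer of $\gamma(g)$ is an elliptic torus of $\bH$. Let $G_\el$ be the set of elliptic elements.

\begin{thm}[Hakim \cite{ha}]
The distribution $\Phi_e$ is given by a locally integrable function $\phi_e$, which is locally constant on the regular set.
\end{thm}

We only need tempered $\pi$, and for these Lemma \ref{germ} gives a stronger statement for all $p$. For regular $g$, let $O(g,f)$ be the integral of $f(h_1gh_2)$ over $H\times H$ modulo the split component of the stabilizer. The Weyl integration formula \cite{rr} is
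$$\int_Gf(g)\,dg=\sum_T\frac1{w_T}\int_T\Delta(t)O(t,f)\,dt,$$
where $T$ runs over the classes of Cartan subsets. Its elliptic terms define a measure $dy$ on $\cY=H\backslash G_\el/H$. We write $\pair{\phi,\phi'}_\el=\int_\cY\phi\,\overline{\phi'}\,dy$.

C. Zhang \cite{z1} proved, for supercuspidal representations, that $\phi_{\ell\otimes\bar\ell}$ has nonzero elliptic norm when $\ell\ne0$, and that inequivalent representations have orthogonal spherical characters. Invariant forms on square-integrable representations are studied in \cite{z2,bp}. For split $\bH$ and unramified $E/F$, the geometric side of a local relative trace formula is obtained in \cite{dhso} and applied to supercuspidal spherical characters in \cite{dh1}. For $\mathrm{PGL}(2)$ the spectral side is computed in \cite{fe,dh2}. Here we treat all tempered representations of all Galois pairs. The space $\cY$ is usually unbounded, so continuous families of spherical characters must be allowed.

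Let $M$ run over the Levi subgroups of $G$ up to conjugacy, and let $\Pi(M)$ be the set of discrete series of $M$. Put $W(M)=N_G(M)/M$. For $\sigma\in\Pi(M)$, let $W_\sigma$ be its stabilizer in $W(M)$ and $\pi_\sigma$ the parabolically induced representation. For $\lambda\in\fa_M^*$, let $\sigma_\lambda$ be the twist of $\sigma$ by $e^{i\lambda}$. We fix compatible rational Euclidean structures on the spaces $\fa_M$, invariant under conjugation and under $\theta$, and use the corresponding measures on all subspaces. Define the Plancherel density $m$ by
$$f(1)=\sum_M|W(M)|^{-1}\int_{\Pi(M)}\tr\pi_\sigma(f)\,m(\sigma)\,d\sigma .$$
We call $\sigma$ \emph{nondegenerate} if $m(\sigma)\neq0$.

Let $\sigma$ be nondegenerate. By Lemma \ref{period}, for smooth $\psi$ supported near $0$,
\begin{equation}\label{per}
\int_H\int_{\fa_M^*}\psi(\lambda)\pair{\pi_{\sigma_\lambda}(h)v,w}\,d\lambda\,dh=\sum_Z\int_Z\psi(\lambda)\,\beta_{\sigma_\lambda,Z}(v,w)\,d\lambda .
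\end{equation}
Here $Z$ runs over finitely many subspaces of $\fa_M^*$, and the $\beta_{\sigma_\lambda,Z}$ are uniquely determined positive semidefinite forms, smooth in $\lambda\in Z$. Let $\cM_{\sigma,Z}$ be the space of linear forms $\beta_{\sigma,Z}(\cdot,w)$, the square of the norm of such a form being $\beta_{\sigma,Z}(w,w)$. The same lemma shows that
\begin{equation}\label{dec}
\cM(\pi_\sigma)=\bigoplus_Z\cM_{\sigma,Z}.
\end{equation}

We call $\tau=(\sigma,Z_1,Z_2)$ an \emph{elliptic triple} if $\sigma$ is nondegenerate and
$$Z_1+Z_2=\fa_M^*,\qquad \cE_\tau:=\cM_{\sigma,Z_1}\otimes\overline{\cM_{\sigma,Z_2}}\neq0 .$$
These triples form a manifold $\sT_M$, with charts $\lambda\mapsto(\sigma_\lambda,Z_1,Z_2)$ for $\lambda\in Z_1\cap Z_2$. The $\cE_\tau$ form a Hermitian vector bundle $\cE$, on which $W(M)$ acts through the unitary intertwining operators. Let $d(Z_1,Z_2)$ be the volume of the parallelepiped spanned by orthonormal bases of $Z_1^\perp$ and $Z_2^\perp$. For a smooth compactly supported section $\xi$ of $\cE$, put
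$$\phi_\xi=\int_{\sT_M}\phi_{\xi(\tau)}\,d\tau,\qquad\text{where}\quad d\tau=\frac{m(\sigma_\lambda)}{d(Z_1,Z_2)}\,d\lambda .$$

\begin{thm}\label{main}
\begin{enumerate}
\item Let $\xi$ be as above. Let $\sigma\in\Pi(M')$ and $e\in\cM(\pi_\sigma)\otimes\overline{\cM(\pi_\sigma)}$ be arbitrary. Then $\pair{\phi_e,\phi_\xi}_\el$ converges absolutely. It vanishes if $M'\neq M$ or $m(\sigma)=0$. Otherwise
$$\pair{\phi_e,\phi_\xi}_\el=\sum_\tau\sum_{s\in W(M)}\pair{e_\tau,(s\xi)(\tau)},$$
where $\tau$ runs over the elliptic triples with first entry $\sigma$, and $e_\tau$ is the component of $e$ in $\cE_\tau$.
\item The maps $\xi\mapsto|W(M)|^{-1/2}\phi_\xi$ extend to a unitary isomorphism
$$\bigoplus_ML^2(\sT_M,\cE)^{W(M)}\ \stackrel{\sim}{\longrightarrow}\ L^2(H\backslash G_\el/H).$$
\end{enumerate}
\end{thm}

Theorem \ref{main} is the relative counterpart of Arthur's theorem \cite{ar3} that the elliptic tempered characters of a group form an orthogonal basis on the elliptic set. It has the following consequences for individual spherical characters.

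\begin{cor}\label{cor}
\begin{enumerate}
\item If $\tau$ is an elliptic triple with $Z_1\cap Z_2=0$, then for $e,e'\in\cE_\tau$,
$$\pair{\phi_e,\phi_{e'}}_\el=\frac{d(Z_1,Z_2)}{m(\sigma)}\sum_{s\in W(M),\ s\tau=\tau}\pair{e,se'} .$$
Every tempered spherical character that is square-integrable on $\cY$ agrees there with a sum of such $\phi_e$.
\item Let $\sigma$ be nondegenerate and $e\in\cM(\pi_\sigma)\otimes\overline{\cM(\pi_\sigma)}$. Then $\phi_e$ vanishes on $G_\el$ if and only if $\sum_{s\in W_\sigma}se$ has zero component in every $\cE_\tau$.
\end{enumerate}
\end{cor}

The theorem of \cite{z1} concerns the supercuspidal part of the summand $M=G$. For example, suppose that $G$ has compact center, $\pi$ is square-integrable of formal degree $d(\pi)$, and $\ell=\int_H\pair{\pi(h)\,\cdot\,,u}dh$. Then $\pair{\phi_{\ell\otimes\bar\ell},\phi_{\ell\otimes\bar\ell}}_\el=|\ell(u)|^2/d(\pi)$.

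As in \cite{z1}, we realize spherical characters as orbital integrals of functions whose nonelliptic orbital integrals vanish. To do so for wave packets, we adapt the truncation method and the $(G,M)$-families of \cite{ar1,ar2,jlr}. We also use the Paley--Wiener theorem of Delorme, Harinck and Sakellaridis \cite{dhsa}.

\section{Proof of Theorem \ref{main}(1)}

Let $\|g\|\ge1$ be a logarithmic norm on $G$, $\Xi$ the Harish-Chandra function, and $\cC(G)$ the Harish-Chandra Schwartz space. Put $\cD=C_c^\infty(G_\el)$ and $f^\vee(g)=f(g^{-1})$. The letters $K,K',K''$ denote compact open subgroups, $e_K$ is the idempotent of $K$, and $[g]$ is the Dirac measure at $g$.

Fix a minimal parabolic pair of $\bH$ and a special maximal compact subgroup $K_H\subset H$ in good position. A semistandard parabolic subgroup $Q_H=L_HU_H$ of $H$ gives a parabolic subgroup $Q=LU$ of $G$. We call these $Q$ and $L$ \emph{$\theta$-stable}. The quotient $\bar L$ of $L$ by the split center of $L_H$ belongs to a Galois pair of the same kind as $G$. We have $\delta_Q^{1/2}=\delta_{Q_H}$ on $Q_H$. Hence (cf.\ \cite[\S1.7]{bp})
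\begin{equation}\label{temp}
\int_H\Xi(h)\|h\|^{-d}\,dh<\infty\quad\text{for large }d.
\end{equation}
For a unitary representation $\rho$ of $L$, define $c_Q:I_Q^G\rho\to\rho$ by $c_Qv=\int_{K_H}v(k)\,dk$. If $\ell$ is $L_H$-invariant, then $\ell c_Q$ is $H$-invariant. The formula for the kernel of $I_Q^G\rho(f)$ gives
\begin{equation}\label{const}
c_Q\,I_Q^G\rho(f)\,c_Q^*=\rho(f^Q),\qquad f^Q(l)=\delta_Q(l)^{1/2}\int_{K_H^2}\int_Uf(k_1luk_2)\,du\,dk_1\,dk_2 .
\end{equation}
We use the following known results.

\medskip\noindent\textbf{(A) Wave packets} \cite{wa,si}. Write $\pi_\lambda=\pi_{\sigma_\lambda}$. A \emph{section} is a smooth map $\lambda\mapsto v(\lambda)\in\pi_\lambda^K$, for some $K$, supported in a small neighborhood of $0$ that depends only on $\sigma$.

Suppose that $\sigma$ is nondegenerate. Near $0$, the standard intertwining operators $J_{P'|P}$ are analytic and are positive multiples of unitary operators. These unitary operators compose transitively, and we use them to identify $\pi_\lambda$ with $I_Q^G\pi_\lambda^L$ for every $Q=LU\supset M$. The operators attached to the $s\in W_\sigma$ form a basis of $\mathrm{End}_G(\pi_\sigma)$. For sections $v,w$, the function $f_{v,w}(g)=\int\pair{\pi_\lambda(g)v,w}d\lambda$ lies in $\cC(G)$, and
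\begin{equation}\label{schur}
\pi_{\sigma'}(\bar f_{v,w})=\sum_{(s,\lambda):\ s\sigma_\lambda=\sigma'}m(\sigma_\lambda)^{-1}\pair{\,\cdot\,,sv(\lambda)}\,sw(\lambda).
\end{equation}

\noindent\textbf{(B) Exponents} \cite[I.4, III.3, V.1]{wa}. Let $\sigma$ be arbitrary. Let $a_1,\dots,a_k$ be independent elements of a split torus, lying in the closed contracting chamber of a minimal parabolic subgroup $P_0$. Put
$$c(\lambda,n)=\delta_{P_0}(a^n)^{-1/2}\pair{\pi_\lambda(a^n)v,w},\qquad a^n=\textstyle\prod a_j^{n_j},\quad n\in\mathbb N^k.$$
In each variable $n_j$, this function satisfies a linear recurrence. Its roots, the \emph{exponents}, have the form $\zeta e^{i\lambda(B)}$ with $|\zeta|\le1$ and $B\in\fa_M$ rational.

Separating the unitary exponents from the others gives $c=\sum_Ic_I$, where $I\subset\{1,\dots,k\}$. The function $c_I$ is smooth in $\lambda$. It has only unitary exponents in $n_I=(n_j)_{j\in I}$, and it decreases exponentially in the other variables $n^I$. The sum $\sum_{I\supset I_0}c_I$ is the weak constant term along the parabolic subgroup defined by $\prod_{j\in I_0}a_j$.

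For nondegenerate $\sigma_\lambda$, the weak constant term along $Q$ has one summand for each conjugate $L'U'\supset M$ of $Q$. Up to conjugation and a positive constant depending only on $L'$, this summand is
$$\pair{\pi_\lambda^{L'}(l)(J_{P_1|P}v)(1),(J_{P_2|P}w)(1)},\qquad P_1=(P\cap L')U',\quad P_2=(P\cap L')\bar U'.$$

\noindent\textbf{(C) The Paley--Wiener theorem.} Let $\cC(H\backslash G)$ be the space of uniformly smooth functions $\varphi$ with $\|\gamma(g)\|^N\varphi\in L^2(H\backslash G)$ for all $N$. By \eqref{temp}, integration over $H$ gives a continuous map $f\mapsto f^H$ from $\cC(G)$ to $\cC(H\backslash G)$. By the polar decomposition \cite{bo}, each coset $HgK$ has a representative with $\|g\|\ll\|\gamma(g)\|$ and $K'g\subset HgK$, where $K'$ depends only on $K$. So on $K$-invariants our map has a continuous section preserving compact supports. In particular, continuous left $H$-invariant maps on $\cC(G)$ factor through it.

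The relative discrete series of Galois pairs are tempered \cite[Proposition 1.7.1]{bp}. The theorem of \cite{dhsa} therefore gives the following statement. There are representations $\sigma_j\in\Pi(M_j)$, compact tori $\cT_j=\{e^{i\lambda}:\lambda\in Z_j\}$, and a continuous isometric $G$-map
$$\iota:\cC(H\backslash G)\longrightarrow\bigoplus_j\cF_j,\qquad \cF_j=C^\infty(\cT_j,\pi_{\sigma_j\chi}),$$
whose adjoint maps $\bigoplus\cF_j$ continuously to $\cC(H\backslash G)$. For each $K$, only finitely many $\cF_j^K$ are nonzero. For each $j$ there are an involution $\theta_j=\Ad(y_j)\theta$, with $y_j\theta(y_j)=1$, and a Levi subgroup $M_j'\supset M_j$ preserved by $\theta_j$, such that $Z_j=(\fa_{M_j'}^*)^{-\theta_j}$ and $\pi_{\sigma_j}^{M_j'}$ is distinguished by the fixed points of $\theta_j$.

By Frobenius reciprocity, $\iota(f^H)_j=\pi(f^\vee)\eta_j$, where $\ell_j=\pair{\cdot,\eta_j}$ is a smooth family of invariant forms. We discard the $j$ for which $\ell_j=0$. Evaluating $\iota^*\iota=1$ at the base point gives
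\begin{equation}\label{pl}
\int_Hf(h)\,dh=\sum_j\int_{\cT_j}\Phi_{\ell_j\otimes\bar\ell_j}(f)\,d\chi .
\end{equation}

\begin{lem}\label{descent}
\begin{enumerate}
\item If $Q\ne G$ is $\theta$-stable, then $f^Q=0$ for all $f\in\cD$. Every regular double coset contains an element of some $\theta$-stable $L$ that is elliptic in $\bar L$. For regular $t\in L$,
$$\Delta(t)^{1/2}O(t,f)=\kappa_Q\,\Delta^L(t)^{1/2}O^L(t,f^Q),\qquad\kappa_Q>0 .$$
\item The integral $\int_G\Delta^{-1/2}|f|$ is a continuous seminorm on $\cC(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $g\in Q$ is regular, the connected centralizer of $\gamma(g)$ lies in $Q_H$. Hence $HQH$ does not meet $G_\el$. The second assertion follows from \cite[Lemma 2.1]{z1}. For the third, use the Iwasawa decomposition of $H$ as in \cite[Lemma 2.2]{z1}. The bijection $(u_1,u_2)\mapsto t^{-1}u_1tu_2$ from $U_H^2$ to $U$ has Jacobian proportional to $\delta_Q(t)^{-1/2}(\Delta(t)/\Delta^L(t))^{1/2}$.

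(2) Since $f^Q\in\cC(L)$, part (1) reduces us to the integral over $G_\el$. Put $f_N=\Xi\|\cdot\|^{-N}$ and $\Lambda=1+\log^+\Delta^{-1}$. For elliptic $g$, the norm estimate for regular conjugacy classes \cite[\S18]{ko}, applied to $\gamma(g)$, gives $\|h_1\|,\|h_2\|\ll\|g\|\,\|h_1gh_2\|\,\Lambda(g)$. Hence
$$\int_\cY O(y,f_N)^2\Lambda^{-2d}dy\ll\int_{H^2}\|h_1\|^{-d}\|h_2\|^{-d}\int_Gf_{N-2d}(g)\,\Xi(h_1gh_2)\,dg\,dh_1\,dh_2 .$$
For large $N$ the inner integral is $\ll\Xi(h_1)\Xi(h_2)$, so the right side is finite by \eqref{temp}. Also $O(t,f_{2N})\ll\|t\|^{-N}O(t,f_N)$ and $\int_T\Lambda^{2d}\|t\|^{-2N}dt<\infty$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

Let $\cI_K$ be the space of tempered bi-$H$-invariant distributions that vanish on every $f$ killing all irreducible tempered representations with nonzero $K$-fixed vectors. The next lemma makes the germ expansions of \cite{hc,ha,rr} uniform at infinity.

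\begin{lem}\label{germ}
Every $\Theta\in\cI_K$ is a locally integrable function, locally constant on the regular set, and $|\Theta(g)|\ll\Delta(g)^{-1/2}\|g\|^N$ for some $N$.

More precisely, the Cartan subsets are covered by finitely many \emph{cells} $\{xae^X:a\in C,\ X\in\omega\}$. Here $\omega$ is compact, and $C$ is a free monoid in the contracting chamber of a parabolic subgroup $P$. On each cell there is a finite expansion
$$\Theta(xae^X)=\sum_i\Theta(f_{i,a})\,\mu_i(X),\qquad|\mu_i(X)|\ll\delta_P(a)^{-1/2}\Delta(xae^X)^{-1/2}.$$
The cells and the functions $\mu_i$, $f_{i,a}$ do not depend on $\Theta$. We have $f_{i,a}=[x]*e_{K'}*[a]*f$, with $K'$ fixed and $f$ in a finite subset of $C_c^\infty(G)$.
\end{lem}

\begin{proof}
We may work in $\bH(E)$. A Cartan subset lies in $x_0S(E)$, where $S$ is a maximal torus of $\bH$ and $\gamma(x_0)\in S(E)$. The group $S(E)/S(F)$ has a cocompact lattice of split elements $a$ with $\theta(a)=a^{-1}$. The root hyperplanes cut this lattice into cones. Each cone defines a parabolic subgroup $P=MN$ opposite to $\theta(P)$.

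Fix a cone and $x\in x_0S(E)$. It suffices to obtain the expansion for $X$ near $0$ and for all $a$ in the cone far from its walls. Indeed, the sets so obtained are the traces of basic neighborhoods in the toric compactification, so finitely many of them cover. Each set of elements $a$ is a finite union of translates of free monoids.

Put $H_1=x^{-1}Hx$, $\theta_1=\Ad(\gamma(x))\theta$ and $\fq=\fm^{-\theta}\cap\fm^{-\theta_1}$. Multiplication by an element of $E$ of trace zero identifies $\fq$ with the Lie algebra of the reductive group $J=M\cap H\cap H_1$. As $a$ moves away from the walls, $\Ad(a^{-1})\fh_1$ tends to $\fm^{\theta_1}+\mathfrak n$. All these spaces are orthogonal to $\fq$, and $\fm^{\theta_1}+\mathfrak n+\fh=\fq^\perp$.

The inverse function theorem now gives analytic submersions $q_a$ from a fixed neighborhood of $1$ to $\fq$, with uniformly bounded Taylor series, such that
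$$xak\in Hxae^{q_a(k)}H,\qquad q_a(e^X)=X\quad(X\in\fq),$$
and $dq_a(1)$ is the orthogonal projection. Thus $\Theta(xak)=\Theta_a(q_a(k))$, where $\Theta_a$ is a $J$-invariant distribution on a fixed open and closed invariant neighborhood of $0$. We extend $\Theta_a$ by zero.

Write $\psi_\nu$ for the additive character attached to an element $\nu$ of the Lie algebra. We use the theorem of Howe and Harish-Chandra \cite[Part II]{hc}. It gives a lattice $\cL_0\subset\fq$ and a conic neighborhood $V$ of the nonzero nilpotent elements with the following property. Fix $\cL=p^n\cL_0$ and $R>0$, and consider the invariant distributions that kill $1_\cL\psi_\nu$ whenever $\nu\notin V$ and $|\nu|>R$. Their restrictions to $\cL$ form a finite-dimensional space. Near $0$, each of them is a combination of the Fourier transforms $\mu_i$ of the nilpotent orbital integrals.

We check this hypothesis for $\Theta_a$, with $n$ and $R$ independent of $\Theta$ and $a$. For large $n$, choose a small compact open subgroup $K_0$ which every $q_a$ maps onto $\cL$, taking Haar measure to Haar measure. For large $\nu\in\fq$, let $K_\nu\subset K_0$ be a congruence subgroup whose radius is a small multiple of $|\nu|^{-1/2}$. On each coset $kK_\nu$, the function $\psi_\nu\circ q_a$ is a multiple of a character $\psi_{\nu'}\circ\log$ of $K_\nu$. Here $|\nu'-\nu|\le\epsilon|\nu|$, where $\epsilon\to0$ as $n\to\infty$.

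If $\Theta_a(1_\cL\psi_\nu)\ne0$, the inverse of one of these characters occurs in a representation generated by its $K$-fixed vectors. That character is then trivial on $K_\nu\cap gKg^{-1}$ for some $g$. So $\nu'$ lies within $O(|\nu|^{1/2})$ of a conjugate of a fixed lattice. For large $|\nu|$, each basic invariant polynomial $I$ therefore satisfies $|I(\nu)|\ll\epsilon|\nu|^{\deg I}$. This forces $\nu\in V$ if $\epsilon$ is small.

By finite dimensionality, $\Theta_a=\sum_i\Theta_a(f_i)\mu_i$ on a fixed neighborhood of $0$, with fixed test functions $f_i$. The functions $f_i\circ q_a$ are invariant under a fixed $K''$, so they form a finite set. Since $\mathfrak g=\fh_1+\bar{\mathfrak p}$, there is a fixed $K'$ with $K'a\subset H_1aK''$. This gives the expansion.

The bounds follow from Harish-Chandra's estimate $|\mu_i|\ll|D_\fq|^{-1/2}$, together with
$$\Delta(xae^X)\asymp\delta_P(a)^{-1}|D_\fq(X)|,\qquad|\Theta(f_{i,a})|\ll\delta_P(a)^{1/2}\|a\|^N .$$
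The last estimate holds because $\Theta$ is tempered. Finally, the case $P=G$, $a=1$ shows that $\Theta$ is an integrable function near every $x$ with $\gamma(x)$ semisimple. The closure of each double coset contains such an $x$.
\end{proof}

By Lemmas \ref{descent} and \ref{germ}, for $\Theta\in\cI_K$ and $f\in\cC(G)$ we have $\Theta(f)=\int_G\Theta f$, and the integral converges absolutely. In the remaining lemmas of this section $\sigma$ is nondegenerate, $\lambda$ is near $0$, and $\beta_Z=\beta_{\sigma_\lambda,Z}$. A section $v$ is \emph{pure of type $Z$} if $\beta_{Z'}(\cdot,v)=0$ on $Z'$ for all $Z'\neq Z$.

\begin{lem}\label{period}
Formulas \eqref{per} and \eqref{dec} hold. The spaces $\cM_{\sigma_\lambda,Z}$ form a vector bundle over $Z$. Every smooth section of this bundle has, near $0$, the form $\beta_Z(\cdot,v)$ with $v$ pure of type $Z$.
\end{lem}

\begin{proof}
Apply \eqref{pl} to $\bar f_{v,w}$ and use \eqref{schur}. This gives \eqref{per} with
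$$\beta_Z=\sum_{k:\ Z_k=Z}\ell_k\otimes\bar\ell_k .$$
The finitely many pairs $(Z_k,\ell_k)$ arise from the $(Z_j,\ell_j)$ by transport under $W(M)$ and multiplication by a constant times $m^{-1/2}$.

The operators $s\in W_\sigma$ are linearly independent. So there are finitely many sections $u_i,u_i'$ with $\sum_i\pair{u_i,su_i'}=\delta_{s,1}$ near $0$. By \eqref{schur}, every section $u$ of small support satisfies
\begin{equation}\label{gen}
u=\sum_i\pi_\lambda(b_i)u_i,\qquad b_i=\bar f_{u_i',mu}.
\end{equation}
Fix $k$. The function $\varphi_u(g)=\int_{Z_k}\ell_k(\pi_\lambda(g)u)\,d\lambda$ lies in the image of $\iota^*$. Hence $\varphi_{u_i}=f_i^H$ with $f_i\in\cC(G)$. Put $v_k=m\sum_i\pi_\lambda(\bar f_i)u_i'$. Then
$$\int_{Z_k}\ell_k(u)=\sum_i\int_Gb_i\varphi_{u_i}=\int_Hf_{u,v_k}=\sum_Z\int_Z\beta_Z(u,v_k).$$
As $u$ is arbitrary, near $0$ the section $v_k$ is pure of type $Z_k$ and $\beta_{Z_k}(\cdot,v_k)=\ell_k$. Evaluation at the $v_k$ shows that the sum in \eqref{dec} is direct. The Gram matrix of the $\ell_k$ with $Z_k=Z$ is $(\ell_k(v_{k'}))$. It is a smooth idempotent, so its rank is constant. This proves the last two assertions.

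Finally, let $\pair{\cdot,\eta}\in\cM(\pi_\sigma)$. It defines a continuous $G$-map $q:f^H\mapsto\pi_\sigma(f^\vee)\eta$. The map $q\iota^*$ kills every element of $\cF_j$ that vanishes at the points conjugate to $\sigma$. Away from these points this follows from the action of the center of $\cC(G)$. Near them it follows from \eqref{gen}, because $u(0)=0$ implies $\pi_\sigma(b_i)=0$. Since $q=q\iota^*\iota$, the vector $\eta$ is a sum of images of the $\eta_j$ under intertwining operators. By (A), $\pair{\cdot,\eta}$ is a combination of the $\ell_k(0)$.
\end{proof}

We now describe the forms $\beta_Z$ by means of $\theta$-stable parabolic subgroups. Suppose that $Q\supset M$ is conjugate to a standard $\theta$-stable subgroup, with Levi subgroup $L$. Transport $\fa_{L_H}$ and its open chamber to a subspace $\fb_Q\subset\fa_M$ and a cone $\fb_Q^+$. Any point of $\fb_Q^+$ determines $Q$, so these cones are disjoint. Each space $\fb=\fb_Q$ is a union of such cones, which form the usual simplicial fan of $\fa_{L_H}$. The letters $\fb,\fb_1,\fb_2$ will denote spaces of this kind, and $Z,Z_1,Z_2$ their annihilators. We identify chambers with parabolic subgroups $Q$, and rays with unit vectors $Y$. The parabolic subgroup of a ray is $Q_Y$.

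When working with a given $\fb$, we conjugate $(M,\sigma)$ so that $\fb=\fa_{L_H}$. Then $c_Q$ is defined on $\pi_\lambda$ for every cone in $\fb$. Its kernel does not depend on the conjugation, since conjugate $\theta$-stable parabolic subgroups are conjugate under $K_H$. Write $\lambda=\lambda'+\lambda''$ with $\lambda'\in Z$ and $\lambda''\in\fb$. Let $\beta^\fb$ be the form $\beta_{\sigma_{\lambda'},Z}$ for the group $\bar L$, viewed on the space of $\pi_\lambda^L$. If $\sigma$ is nontrivial on the split center of $L_H$, put $\beta^\fb=0$.

For a chamber $Q$ of $\fb$, write $\lambda''=\sum_Yx_{Q,Y}Y$, with $x_{Q,Y}=0$ unless $Y$ is a ray of $Q$. Let $p_Q(\lambda)$ be $\prod_{Y\in Q}ix_{Q,Y}$ times the covolume of these rays. A \emph{family} is a collection of smooth functions $e_Q(\lambda)$ such that $e_Q=e_{Q'}$ whenever $Q,Q'$ are adjacent and $\lambda''$ lies in the hyperplane between them. For example, $x_Y=(x_{Q,Y})_Q$ is a family.

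Let $T$ be a truncation parameter for $H$, tending to infinity along a regular dominant ray, and let $T_Q\in\fb_Q^+$ be its projection. For a family $e$, the function
$$\Omega^T(e)=\sum_Qe_Q(\lambda)\,e^{i\lambda(T_Q)}p_Q(\lambda)^{-1}$$
is smooth \cite[\S6]{ar1}. Every family can be written as $e_Q=\mathbf e(\lambda',x_Q)$, where $x_Q=(x_{Q,Y})_Y$ and
\begin{equation}\label{interp}
\mathbf e(\lambda',x)=\sum_S\sum_{S'\subset S}(-1)^{|S\setminus S'|}\,e_{Q(S')}\Big(\lambda'+\sum_{Y\in S'}x_YY\Big).
\end{equation}
Here $S$ runs over the cones, viewed as sets of rays, and $Q(S')$ is a chosen chamber containing $S'$. Indeed, at $x=x_Q$ the terms with $S\not\subset Q$ vanish, and the others add up to $e_Q$.

\begin{lem}\label{family}
Let $e$ be a compactly supported family on the chambers of $\fb$.
\begin{enumerate}
\item If $\fb\cap\fb_1=0$, then $\int_{Z_1}\Omega^T(e)\to(2\pi)^{\dim\fb}d(Z,Z_1)^{-1}\int_{Z\cap Z_1}e$.
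\item If $Y$ is a ray of $\fb$ not in $\fb_1$, then $\int_{Z_1}\Omega^T(x_Ye)\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Cut off $\mathbf e$ and write $\mathbf e(\lambda',x)=\int\hat{\mathbf e}(\lambda',u)e^{iu\cdot x}du$. We have $\lambda(T_Q)=t\cdot x_Q$, where $t_Y=\pair{T_Q,Y}$ for any $Q\ni Y$. Thus
$$\Omega^T(e)=\int\hat{\mathbf e}(\lambda',u)\,\Gamma(\lambda,t+u)\,du,\qquad\Gamma(\lambda,t)=\sum_Qe^{it\cdot x_Q}p_Q^{-1}.$$
Replacing $e$ by $x_Ye$ amounts to applying $-i\partial/\partial t_Y$. The function $\Gamma$ and its derivatives grow polynomially in $t$, so we may restrict to $|u|\le\epsilon|T|$. Then $\Gamma(\lambda,t+u)$ is the integral of $e^{i\lambda(B)}$ over the polytope $\{B\in\fb:\pair{B,Y}\le t_Y+u_Y\text{ for all }Y\}$, and its derivative in $t_Y$ is the integral over the facet attached to $Y$.

Let $\psi$ be a cutoff equal to $1$ on the support of $e$. The function $\int_{Z_1}\psi(\lambda)\hat{\mathbf e}(\lambda',u)e^{i\lambda(B)}d\lambda$ decreases rapidly in $u$ and in the distance from $B$ to $\fb_1$. In case (1) the polytopes exhaust $\fb$, and Fourier inversion gives the limit. In case (2), the facet for $u=0$ is the convex hull of the $T_Q$ with $Q\ni Y$. It lies in the union of the cones having $Y$ as a ray, and these do not meet $\fb_1$. For small $\epsilon$, our facets are thus at distance $\gg|T|$ from $\fb_1$.
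\end{proof}

\begin{lem}\label{trunc}
There are functions $u_T\in C_c^\infty(H)$ tending boundedly to $1$, and smooth positive functions $r_\fb(\lambda)$, with the following property. For sections $v,w$, the function
$$U^T(\lambda)=\sum_\fb\sum_Qr_\fb\,\beta^\fb(c_Qv,c_{\bar Q}w)\,e^{i\lambda(T_Q)}p_Q(\lambda)^{-1}$$
extends continuously across the zeros of the $p_Q$, and $U^T(\lambda)-\int_Hu_T(h)\pair{\pi_\lambda(h)v,w}dh$ tends to $0$ uniformly in $\lambda$.
\end{lem}

\begin{proof}
The $K_H$-double cosets in $H$ are indexed by the dominant points $X$ of a lattice. Let $\varphi_G(X)$ be the integral of $\pair{\pi_\lambda(h)v,w}$ over the double coset of $X$. For a standard $\theta$-stable $Q$, let $\varphi_Q(X)$ be the analogous integral over $L_H$ of the weak constant term of $\pair{\pi_\lambda(\cdot)e_{K_H}v,e_{K_H}w}$. It is zero unless $X$ is $L_H$-dominant. We normalize it by the constant that compares the volumes of double cosets in $H$ and in $L_H$, which depends only on $L_H$. By (A) and (B), the integrand of $\varphi_Q$ is a sum of terms
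$$r(\lambda)\pair{\pi_\lambda^L(l)c_{Q'}v,c_{\bar Q'}w}.$$
Here $Q'\supset M$ runs over the conjugates of $Q$, and $r>0$ is smooth and depends only on $\fb_{Q'}$. Suppose that $Q_1\supset Q$ is obtained by adding one simple root $\alpha$ of $H$. Then (B) and the equality $\delta_Q^{1/2}=\delta_{Q_H}$ give, for $X$ dominant for $Q_1$,
\begin{equation}\label{est}
|\varphi_{Q_1}(X)-\varphi_Q(X)|\ll(1+|X|)^Ne^{-\epsilon\alpha(X)}.
\end{equation}
With Arthur's characteristic functions $\hat\tau_Q$ for $H$, put, for arbitrary $T$,
$$U_0^T=\sum_X\sum_Q(-1)^{\dim\fa_{L_H}}\hat\tau_Q(X-T)\,\varphi_Q(X).$$
Given $X$, write $X-T=X_+-X_-$, where $X_-$ is a nonnegative combination of a set $I$ of simple coroots and $X_+$ is a positive combination of the others. The $Q$ that contribute are those whose set of simple roots contains $I$ and is nonnegative on $X$. The dominant $X$ for which $I$ consists of all the simple roots give the integral of $\pair{\pi_\lambda(h)v,w}$ over a compact set $H^T$.

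Let $X$ be any other point that contributes. We claim that $\alpha(X)\gg|X|+|T|$ for some $\alpha\notin I$, provided that $T$ lies in a small cone about our ray, or that $|X|/|T|$ is large. By homogeneity and compactness, it suffices to consider limit configurations with $T$ in that cone and $\alpha(X)\le0$ for all $\alpha\notin I$, and to show that $X=T=0$. We have $0\ge\pair{X,X_+}\ge|X_+|^2$, so $X_+=0$. Then $0\ge\alpha(X)\ge\alpha(T)$ for $\alpha\notin I$, so $T=0$. Finally $0\le\pair{X,X_-}=-|X|^2$. This proves the claim.

Pair the terms according to this root $\alpha$ and apply \eqref{est}. It follows that $U_0^T$ is continuous in $\lambda$ and of polynomial growth in $T$. In the cone, it differs from the integral over $H^T$ by $O(e^{-\epsilon|T|})$.

Choose a Schwartz function $\kappa$ whose Fourier transform has small support and equals $1$ near $0$. Put
$$U^T=\int\kappa(S)U_0^{T+S}dS,\qquad u_T=\int_{|S|\le\epsilon|T|}\kappa(S)1_{H^{T+S}}\,dS .$$
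It remains to compute $U^T$ for generic $\lambda$. After integration against a test function of $\lambda$, the sum over $X$ converges for each $Q$ separately, by \eqref{temp}. Expand the smoothed $\hat\tau_Q$ as a Fourier integral, and apply \eqref{per} to $\bar L$. Multiplication by a character of $L_H$ translates $\lambda''$, and only small translations occur. So the term of $Q'$ is the tensor product of the measure \eqref{per} for $\bar L$, in the variable $\lambda'$, with the Fourier transform of the smoothed $(-1)^{\dim\fa_{L_H}}\hat\tau_Q(\cdot-T)$, in the variable $\lambda''$. Away from finitely many hyperplanes, the first factor is a positive multiple of $r\beta^\fb$, and the second is $e^{i\lambda(T_{Q'})}p_{Q'}^{-1}$.
\end{proof}

\begin{lem}\label{closed}
The $c_Q$ and $r_\fb$ can be multiplied by positive constants, without changing $U^T$, so that $(c_Qv)_Q$ is a family modulo the radical of $\beta^\fb$. The form $\beta_Z$ vanishes unless $Z$ is one of the spaces $\fb^\perp$. In that case, for every chamber $Q$ of $\fb$,
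$$\beta_Z(v,w)=(2\pi)^{\dim\fb}\,r_\fb\,\beta^\fb(c_Qv,c_Qw).$$
\end{lem}

\begin{proof}
We use induction on the rank of $H$. Suppose that $\dim\fb\ge2$. Two adjacent chambers $Q,Q'$ generate a proper parabolic subgroup $Q_1=L_1U_1$, and $c_Q=c^{L_1}_{Q\cap L_1}c_{Q_1}$. By induction, applied to $\bar L_1$, we have $c_{Q'}\equiv t\,c_Q$ on the wall. The constant $t>0$ depends only on the oriented hyperplane. Divide each $c_Q$ by the product $t_Q$ of these constants over the hyperplanes separating a base chamber from $Q$. This produces a family, and $t_Qt_{\bar Q}$ does not depend on $Q$.

The terms of $U^T$ with $\dim\fb\ne1$ are therefore smooth. Those with $\dim\fb=1$ have at most simple poles, along distinct hyperplanes. As $U^T$ is continuous, their residues vanish:
\begin{equation}\label{res}
\beta^\fb(c_Qv,c_{\bar Q}w)=\beta^\fb(c_{\bar Q}v,c_Qw)\quad\text{on }Z .
\end{equation}
Thus every term of $U^T$ is $\Omega^T$ of a family. Lemma \ref{family}(1) with $\fb_1=0$, compared with \eqref{per}, shows that only the spaces $Z=\fb^\perp$ occur, and that $\beta_Z(v,w)=(2\pi)^{\dim\fb}r_\fb\beta^\fb(c_Qv,c_{\bar Q}w)$.

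It remains to treat $\dim\fb=1$. Let $\lambda\in Z$. Both $c_Q$ and $c_{\bar Q}$ map $\pi_\lambda$ onto the finite-dimensional Hilbert space $\pi_\lambda^L/\mathrm{rad}\,\beta^\fb$. By \eqref{res}, $c_{\bar Q}=b\,c_Q$ with $b$ self-adjoint. Since $\beta_Z\ge0$, the operator $b$ is positive. Let $\ell$ be a nonzero linear form on this space with $\ell b=t\ell$. By \eqref{const}, the spherical character of $\ell c_Q$ is $f\mapsto\Phi^L_{\ell\otimes\bar\ell}(f^Q)$, and likewise for $\bar Q$. By Lemma \ref{germ}, $\Phi^L_{\ell\otimes\bar\ell}$ depends only on regular orbital integrals. Lemma \ref{descent}(1) now gives $t^2=\kappa_Q/\kappa_{\bar Q}$. So $b$ is a positive scalar independent of $\lambda$.
\end{proof}

We call a section $v$ \emph{$Z_1$-cuspidal} if $c_{Q_Y}v=0$ on $Z_1$ for every ray $Y$ of $\fb_1$. By Lemma \ref{closed}, any $\pair{\cdot,\eta}\in\cM_{\sigma_\lambda,Z_1}$ factors through each of these $c_{Q_Y}$. Hence \eqref{const} and Lemma \ref{descent}(1) give
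\begin{equation}\label{cusp}
c_{Q_Y}\,\pi_\lambda(f')\,\eta=0\qquad(f'\in\cD,\ Y\in\fb_1).
\end{equation}

\begin{lem}\label{limit}
Let $v$ be $Z_1$-cuspidal. Suppose that $w$ is either $Z_1$-cuspidal, or pure of a type $Z_2$ with $Z_1+Z_2=\fa_M^*$. Then
$$\lim_T\int_Hu_T(h)\int_{Z_1}\pair{\pi_\lambda(h)v,w}\,d\lambda\,dh=\sum_{Z+Z_1=\fa_M^*}\frac1{d(Z,Z_1)}\int_{Z\cap Z_1}\beta_Z(v,w)\,d\lambda .$$
\end{lem}

\begin{proof}
By Lemmas \ref{family}(1), \ref{trunc} and \ref{closed}, the terms of $U^T$ with $\fb\cap\fb_1=0$ give the right side. Suppose that $\fb\cap\fb_1\neq0$. If $w$ is pure, put $w_Q=c_{\bar Q}w$. If $w$ is cuspidal, choose a chamber $Q_0$ of $\fb$ with a ray in $\fb_1$, and put $w_Q=c_{\bar Q}w-c_{Q_0}w$.

In both cases $w_Q=c_{\bar Q}w$ on $Z_1$. Modulo the radical of $\beta^\fb$, the $w_Q$ form a family that vanishes on $Z$. This radical depends only on $\lambda'$. So \eqref{interp} and Taylor's formula give $w_Q\equiv\sum_Yx_{Q,Y}w_Q^Y$, with vector-valued families $w^Y$. On $Z_1$, the term of $\fb$ is therefore
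$$\sum_Y\Omega^T(x_Ye^Y),\qquad e_Q^Y=r_\fb\,\beta^\fb(c_Qv,w_Q^Y).$$
For $Y\notin\fb_1$, the integral of the summand tends to $0$ by Lemma \ref{family}(2).

Let $Y\in\fb_1$. Only the chambers $Q\ni Y$ contribute, and for these $c_Q$ factors through $c_{Q_Y}$. If we replace $c_{Q_Y}v$ by any constant vector, the summand is still smooth, by Lemma \ref{closed} for the Levi subgroup of $Q_Y$. But $c_{Q_Y}v$ is a combination of constant vectors with smooth coefficients that vanish on $Z_1$. So the summand vanishes on $Z_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Lemma \ref{period} and a partition of unity, we may assume that
$$\xi=m^{-1}\,\beta_{Z_1}(\cdot,w)\otimes\overline{\beta_{Z_2}(\cdot,v)},$$
where $w$ and $v$ are pure of types $Z_1$ and $Z_2$. Put $f=f_{v,w}$. We compute the orbital integrals of $f$, which converge almost everywhere by Lemma \ref{descent}(2).

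Write $\beta_{Z_2}(\cdot,v)=\pair{\cdot,\eta}$, and let $f'\in\cD$. Integrating over $h_2$ by means of \eqref{per}, we find
$$\int_GO(g,f)f'(g)\,dg=\int_H\int_{Z_2}\pair{\pi_\lambda(h)\pi_\lambda(f')\eta,w}\,d\lambda\,dh ,$$
where the integral over $H$ converges absolutely. By \eqref{cusp}, any smooth extension of $\pi_\lambda(f')\eta$ is $Z_2$-cuspidal. By Lemma \ref{limit}, the right side equals $\int\Phi_{\xi(\tau)}(f')\,d\tau$. Thus $O(f)=\phi_\xi$ on $G_\el$.

Next let $Q\ne G$ be $\theta$-stable. By \eqref{const} and \eqref{schur}, $f^Q$ is a sum, over the conjugates $Q'\supset M$ of $Q$, of wave packets
$$\int(m^L/m)\pair{\pi_\lambda^L(l)c_{Q'}v,c_{Q'}w}\,d\lambda .$$
Apply Lemma \ref{closed} to $\bar L$ and to $G$. The forms $\beta_Z^L$ for this wave packet have $Z=\fb^\perp$ with $\fb\supset\fb_{Q'}$, and their pullbacks by $c_{Q'}$ are positive multiples of $\beta_Z$. The nonzero space $\fb_{Q'}$ cannot lie in both $\fb_1$ and $\fb_2$. By purity and \eqref{per}, the integral of the wave packet over $L_H$ vanishes, either on the left or on the right. By Lemma \ref{descent}(1), $O(f)=0$ almost everywhere outside $G_\el$.

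It follows that $\pair{\phi_e,\phi_\xi}_\el=\int_G\phi_e\bar f=\Phi_e(\bar f)$, with absolute convergence. If $e=\ell_1\otimes\bar\ell_2$ belongs to $\pi_{\sigma'}$, then \eqref{schur} gives
$$\Phi_e(\bar f)=\sum_{s\sigma_\lambda=\sigma'}m^{-1}\,\ell_1(sw)\,\overline{\ell_2(sv)} .$$
By purity, $\ell_1(sw)$ is the inner product of the $sZ_1$-component of $\ell_1$ with $\beta_{sZ_1}(\cdot,sw)$, and likewise for $\ell_2$. This is the stated formula.
\end{proof}

\section{Proof of Theorem \ref{main}(2)}

The bounds of Lemma \ref{germ} are uniform in compact families. So we may integrate the formula of part (1), and we find that the map in part (2) is an isometry. We must prove that it is onto.

Let $\fZ$ be the algebra of smooth, compactly supported, Weyl-invariant functions on $\coprod_M\Pi(M)$. It acts on $\cC(G)$ by $\pi_\sigma((zf)^\vee)=z(\sigma)\pi_\sigma(f^\vee)$. It acts on tempered distributions by $\pair{z\Theta,f}=\pair{\Theta,\bar zf}$, where $\pair{\Theta,f}=\Theta(\bar f)$. If $\Theta$ is bi-$H$-invariant, then $z\Theta\in\cI_K$ for some $K$ depending only on the support of $z$.

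Let $f\in\cD$. By \eqref{const}, $(zf)^Q=0$ for $Q\neq G$, so $O(zf)$ vanishes outside $G_\el$. Since $z$ commutes with translations, $O(zf)$ agrees on $G_\el$ with the distribution $z(O(f))$. By Lemmas \ref{descent} and \ref{germ}, $O(zf)\in L^2(\cY)$, and $\pair{O(zf),O(z'f')}_\el=\pair{O(\bar z'zf),O(f')}_\el$ for $f'\in\cD$. Thus $z\cdot O(f)=O(zf)$ defines a $*$-representation of $\fZ$ on a dense subspace of $L^2(\cY)$. It is bounded by the supremum norm, because strictly positive smooth functions have smooth square roots. Let $\nu_f$ be the spectral measure of $O(f)$.

\begin{lem}\label{generic}
The image of the isometry contains the spectral subspace of $\{m\ne0\}$.
\end{lem}

\begin{proof}
Let $f,f'\in\cD$, and let $z$ be supported near the orbit of a nondegenerate $\sigma$. Write $\ell_k=\pair{\cdot,\eta_k}$ for the forms in the proof of Lemma \ref{period}. Fourier inversion and \eqref{per} give
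$$\int_GO(zf)f'=\frac1{|W_\sigma|}\int_H\sum_k\int_{Z_k}zm\,\pair{\pi_\lambda(h)\pi_\lambda(f')\eta_k,\pi_\lambda(\bar f)\eta_k}\,d\lambda\,dh .$$
Both vectors are $Z_k$-cuspidal by \eqref{cusp}. By Lemma \ref{limit}, $O(zf)=\phi_\xi$ on $G_\el$, where
$$\xi(\sigma_\lambda,Z,Z')=\frac z{|W_\sigma|}\sum_{Z_k=Z'}\beta_Z(\cdot,\pi_\lambda(\bar f)\eta_k)\otimes\bar\ell_k .$$
Averaging $\xi$ over $W(M)$ does not change $\phi_\xi$.
\end{proof}

It remains to show that no $\nu_f$ charges $\{m=0\}$. We recall the local structure of this set \cite{wa,si}. Let $\Sigma_\sigma$ be the set of reduced roots $\alpha$ for which Harish-Chandra's function $\mu_\alpha$ vanishes at $\sigma$. The corresponding reflections generate a group $W_\sigma^0$, and $W_\sigma=W_\sigma^0\rtimes R_\sigma$. Put $\varpi(\lambda)=\prod_{\alpha\in\Sigma_\sigma^+}\lambda(\alpha^\vee)$. Near $0$, $m(\sigma_\lambda)$ is $\varpi^2$ times a positive analytic function. The rank one intertwining operator of $\alpha$ has a simple pole if $\alpha\in\Sigma_\sigma$, and is regular otherwise.

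\begin{lem}\label{symmetry}
Let $\theta'=\Ad(y)\theta$ with $y\theta(y)=1$. Suppose that $\theta'$ preserves $M$, and that $\sigma\in\Pi(M)$ is distinguished by the fixed points of $\theta'$. Then $\theta'$ preserves $\Sigma_\sigma$.
\end{lem}

\begin{proof}
We work in $\bH(E)$. Replacing $\bH$ by an inner form, we may assume that $\theta'=\theta$, so that $M=\mathbf M(E)$ for an $F$-subgroup $\mathbf M$. Put $\sigma^*=\sigma^\vee\circ\theta$. Since $\mu_\alpha(\sigma^*)$ is a positive multiple of $\mu_{\theta\alpha}(\sigma)$, it suffices to show that
$$\mu_\alpha(\sigma_\lambda)=\mu_\alpha((\sigma^*)_\lambda)\quad\text{for all }\lambda.$$
We prove this for every irreducible distinguished $\sigma$. By the geometric lemma \cite[Corollary 5.5]{moy}, the cuspidal support of $\sigma$ is represented by a distinguished representation of a Levi subgroup preserved by $\theta$. (The modulus characters occurring there are trivial for Galois pairs \cite{lr}.) The $\mu$-functions are multiplicative, so we may assume that $\sigma$ is supercuspidal. Twisting by an unramified $\chi$ with $\chi^*=\chi$ does not affect the assertion, so we may also assume that $\sigma$ is unitary.

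We globalize $\sigma$ by a Poincar\'e series, as in \cite{ps}. The algebraic numbers in $F$ form a field with the same absolute Galois group as $F$. Hence $E$, $\bH$ and $\mathbf M$ descend to a totally imaginary number field $k$ dense in $F$. We may assume that the split center of $M$ is split over the resulting quadratic extension $k'$. Let $v_0$ be the place given by $F$.

Define a compactly supported function $\varphi=\prod\varphi_v$ on $\mathbf M(\mathbb A_k)\backslash\mathbf M(\mathbb A_{k'})$, with $\varphi(1)\neq0$, as follows. At $v_0$, take $\int\ell(\sigma(g)u)\chi(g)\,d\chi$, where $\ell$ is an invariant form, $\ell(u)\ne0$, and $\chi$ runs over the torus of characters $e^{i\lambda}$ with $\theta\lambda=-\lambda$. At the other finite places, take the characteristic function of the orbit of the base point under a special maximal compact subgroup, hyperspecial almost everywhere. At infinity, take the support so small that the base point is the only rational point in the support of $\varphi$.

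The series $\sum_{\delta\in\mathbf M(k)\backslash\mathbf M(k')}\varphi(\delta g)$ is nonzero and cuspidal. So it pairs nontrivially with some cuspidal automorphic representation $\Pi$. By unfolding, each $\Pi_v$ is distinguished, $\Pi_{v_0}=\sigma\chi$ with $\chi^*=\chi$, and $\Pi_v$ is spherical at the other finite places.

At a place that splits in $k'$, distinction means that $\Pi_v^*\cong\Pi_v$. Let $v\ne v_0$ be nonsplit. The cuspidal support of $\Pi_v$ is a distinguished unramified character $\chi_v$ of a Levi subgroup $\mathbf M'(k'_v)$ preserved by $\theta$. By Kneser's theorem, $\mathbf M'(k_v)$ maps onto the abelianized cohomology group $H^0_{\rm ab}(k_v,\mathbf M')$, and these groups admit norm maps. So any $g\theta(g)$ lies in $\mathbf M'(k_v)$ modulo the derived group, and $\chi_v^*=\chi_v$.

Thus the cuspidal representations $\Pi$ and $\Pi^*$ have the same $\mu$-functions at every $v\ne v_0$, and the same unramified components. Apply the functional equation $J_{P|\bar P}J_{\bar P|P}=1$ of the global intertwining operators, in the rank one Levi subgroup of $\alpha$, to both of them. It shows that their $\mu$-functions agree at $v_0$ as well.
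\end{proof}

\begin{lem}\label{walls}
Let $\sigma\in\sigma_j\cT_j$. Then $\varpi$ does not vanish identically on $Z_j$, and the orthogonal symmetry with fixed space $Z_j$ preserves $\Sigma_\sigma$.
\end{lem}

\begin{proof}
Suppose that $m$ vanishes on $\sigma_j\cT_j$. Move $\sigma$ to a point where $\ell_j\ne0$, and choose a section $v$ with $\ell_j(v)\neq0$. Some $\alpha\in\Sigma_\sigma$ has $\alpha^\vee\perp Z_j$. For a bump function $\psi\ge0$ with $\psi(0)=1$, put
$$f_\epsilon(g)=\int\psi(\lambda(\alpha^\vee)/\epsilon)\,\pair{\pi_\lambda(g)v,v}\,m\,d\lambda .$$
By \eqref{pl} and \eqref{schur}, extended by continuity, $\int_Hf_\epsilon$ is bounded below by a positive constant.

Now compute this integral by the Cartan decomposition of $H$. It is a finite sum of sums over $n\in\mathbb N^k$ of wave packets of the functions $c_I$ of (B). The operators $J_{P_1|P}$ and $J_{P_2|P}$ in (B) cross disjoint sets of walls. So $\varpi c_I$ is a finite sum of terms
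$$\zeta^{n_I}e^{i\lambda(\sum_In_jB_j)}\rho(\lambda,n^I),$$
where the $B_j$ are independent, $\zeta$ is unitary, and $\rho$ is smooth and decreases exponentially in $n^I$. The other factor $\varpi$ of $m$ is divisible by $\lambda(\alpha^\vee)$. The Fourier transform of $\lambda(\alpha^\vee)\psi(\lambda(\alpha^\vee)/\epsilon)$ is a measure of total mass $O(\epsilon)$. Its convolution with a Schwartz function has sum $O(\epsilon)$ over a lattice. Hence $\int_Hf_\epsilon=O(\epsilon)$, a contradiction.

So $\sigma_j\cT_j$ contains nondegenerate points at which $\beta_{Z_j}\ne0$. By Lemma \ref{closed}, $Z_j=\fb^\perp$ with $\beta^\fb\neq0$. Then one of the tori in (C) for the group $\bar L$ passes through such a point and has the full dimension $\dim Z_j$. For this torus the two Levi subgroups in (C) coincide. We obtain an involution $\theta'$ that preserves $M_j$, acts by $1$ on $\fb$ and by $-1$ on $Z_j$, and distinguishes every element of $\sigma_j\cT_j$. The symmetry in question is $-\theta'$, so Lemma \ref{symmetry} applies.
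\end{proof}

Let $z_0\in\fZ$ be the characteristic function of the Weyl orbit of a component of $\Pi(M)$. We regard $m$ as the element $z_0m$ of $\fZ$.

\begin{lem}\label{torsion}
Let $f\in z_0\cC(G)$. If all tempered bi-$H$-invariant distributions kill $mf$, then they all kill $f$.
\end{lem}

\begin{proof}
Choose $K$ so small that $f$ is bi-$K$-invariant and the representations in the support of $z_0$ are generated by their $K$-fixed vectors. Let $\mathcal A$ be the corresponding block of $\cC(K\backslash G/K)$. Put
$$\mathcal N=z_0\cC(H\backslash G)^K,\qquad \mathcal R=\overline{\mathcal N}\otimes_{\mathcal A}\mathcal N .$$
A distribution $\Theta$ as in the statement defines a linear form on $\mathcal R$, through $(f_1^H,f_2^H)\mapsto\Theta(f_1*\bar f_2^\vee)$. The number $\Theta(f)$ is the value of this form on an element $\mathbf f\in\mathcal R$ that depends only on $f$.

Let $\fm\subset\fZ$ be the ideal of a point $\sigma$. Every linear form on $\mathcal R/\fm^n\mathcal R$ is a continuous invariant pairing, and so comes from some $\Theta$. Hence $m\mathbf f=0$ in the $\fm$-adic completion $\hat{\mathcal R}$. We will show that $m$ acts injectively on $\hat{\mathcal R}$, for every $\sigma$. This suffices. Indeed, by (C) and the theorems of Schwarz and Malgrange, $\mathcal R$ is a quotient of some $C^\infty(\mathbb R^a)^b$. By Whitney's spectral theorem, an element that vanishes in every completion is killed by every continuous linear form.

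Let $\cO$ be the ring of formal power series on $\fa_M^*$ and $\cO(Z)$ its quotient attached to a subspace $Z$. Put $\cO_0=\cO^{W_\sigma^0}$ and $V=\pi_\sigma^K$. We use the description of the completed Schwartz algebra in \cite{os}. After the action of $W_\sigma$ is linearized, $\hat{\mathcal A}=(\cO_0\otimes\mathrm{End}\,V)^{R_\sigma}$. The bimodule $\cO_0\otimes V$ gives a Morita equivalence of $\hat{\mathcal A}$ with a twisted crossed product of $\cO_0$ by $R_\sigma$. By (C), $\hat{\mathcal N}$ is a direct summand of a sum of modules $\cO(Z)\otimes V$, where the $Z$ are conjugates of spaces $Z_j$. Therefore $\hat{\mathcal R}$ is a direct summand of a sum of modules
$$\cO(Z)\otimes_{\cO_0}\cO(Z'),$$
where $Z$ and $Z'$ have the two properties in Lemma \ref{walls}.

Such a module does not change if we move $Z$ or $Z'$ by $W_\sigma^0$. So we may assume that both meet the open positive chamber of $\Sigma_\sigma$. Their symmetries $\vartheta,\vartheta'$ then preserve this chamber and fix a common point $\lambda_0$ in it. Choose basic invariants of $W_\sigma^0$ that span a space stable under $\vartheta$ and $\vartheta'$. Then $\vartheta,\vartheta'$ act linearly on the affine space $S=\fa_{M,\mathbb C}^*/W_\sigma^0$.

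The map $Z_{\mathbb C}\to S^\vartheta$ is finite, and it is \'etale at $\lambda_0$. So it is a finite map of smooth varieties of equal dimension, and hence flat. The same holds for $Z'$. Our module is thus free over the completed local ring of the linear space $S^\vartheta\cap S^{\vartheta'}$. This space contains the image of $\lambda_0$, where $\varpi^2\neq0$. Hence $m$ acts injectively.
\end{proof}

\begin{lem}\label{decay}
Suppose that $\nu_f$ charges $\{m=0\}$ for some $f\in\cD$. Then there are $z_0$ and $\Psi\in z_0L^2(\cY)$ such that $m\Psi=0$, $\pair{O(f),\Psi}_\el\ne0$, and $|\Psi(t)|\ll\Delta(t)^{-1/2}\|t\|^{-N}$ on the elliptic Cartan subsets for every $N$.
\end{lem}

\begin{proof}
Choose a component on which $\{m=0\}$ is charged, let $z_0$ correspond to it, and lift $\nu_f$ to $\fa_M^*$. Among the affine subspaces of $\{m=0\}$ with rational direction and positive mass, choose one, $\ff$, of minimal dimension. Its proper affine subspaces with rational direction have mass zero.

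Consider the finitely many exponents attached to the cells of Lemma \ref{germ} and to the Cartan decomposition of $H$, together with the constant $1$. We can choose the origin $\sigma$ in the support of $\nu_f|_\ff$ so that $W_\sigma$ acts trivially on $\ff$, and so that any two of these exponents that agree at $0$ agree on $\ff$.

Write $\lambda=\lambda_1+\lambda_2$ with $\lambda_1\in\ff$ and $\lambda_2\perp\ff$. Let $z$ be a test function on $\ff$ supported near $0$, and $\psi$ a bump function equal to $1$ near $0$. Put
$$z_\epsilon=z(\lambda_1)\,\psi(|\lambda_2|/\epsilon),\qquad\Psi=\lim_{\epsilon\to0}z_\epsilon\cdot O(f)\in L^2(\cY).$$
Then $m\Psi=0$. If $z\ge0$ and $z(0)>0$, then $\pair{O(f),\Psi}_\el>0$. We prove the bound for every $z$.

Let $f'\in\cD$, and suppose that $f$ and $f'$ are bi-invariant under a fixed $K$. Let $|h|$ be a linear function of the Cartan projection of $h$ that is positive on the dominant cone. For $t>0$, put $\mathcal B=\int_He^{-t|h|}e_K\pi_\lambda(h)e_K\,dh$. By dominated convergence,
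$$\int_GO(z_\epsilon f)f'=\frac1{|W_\sigma|}\lim_{t\to0^+}\int z_\epsilon\,m\ \tr\big(\mathcal B\,\pi_\lambda(f')\,\mathcal B\,\pi_\lambda(f^\vee)\big)\,d\lambda .$$
By (B), near $(\lambda,t)=(0,0)$ the function $\mathcal B$ is an analytic function divided by a product of factors $t-i\lambda(B)$. By the choice of $\sigma$, all these $B$ are orthogonal to $\ff$. Partial fractions reduce the denominators to the form $t^a\prod_j(t-i\lambda(B_j))^{b_j}$ with independent $B_j$. For independent $B_j$, the distribution $\prod_j(t-i\lambda(B_j))^{-b_j}$ depends smoothly on $t\ge0$. Taking the constant term in $t$, we get a finite sum of analytic functions times homogeneous distributions in $\lambda_2$. Taylor's formula in $\lambda_2$ then gives the constant term in $\epsilon$:
\begin{equation}\label{psi}
\int_G\Psi f'=\int_\ff z(\lambda)\sum_\partial\tr\big(C_\partial(\lambda)\,\partial\pi_\lambda(f')\big)\,d\lambda .
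\end{equation}
The sum is over finitely many derivatives $\partial$ in $\lambda$. The $C_\partial$ are analytic and independent of $z$ and $f'$.

Consider an elliptic cell. For each $a$, the function $X\mapsto\Psi(xae^X)$ lies in the span of the $\mu_i$, since it is a limit of such functions. On this finite-dimensional space, any norm is equivalent to the maximum of the values at finitely many fixed regular points $X_0$. So it suffices to prove that
$$g(n)=\delta_P(a^n)^{-1/2}\,\Psi(xa^ne^{X_0})$$
decreases rapidly on $\mathbb N^k$. We know that $g$ is square-summable, since $\Psi\in L^2(\cY)$.

By the proof of Lemma \ref{germ}, $\Psi(xae^{X_0})=\int_G\Psi f'$ for $f'=[x]*e_{K'}*[ae^{X_0}]*e_{K''}\in\cD$, with $K',K''$ independent of $a$. By \eqref{psi}, (B) and the choice of $\sigma$, we obtain a finite sum
$$g(n)=\sum_{I,\chi}\int_\ff z(\lambda)\,\chi_\lambda(n_I)\,\rho_{I,\chi}(\lambda,n)\,d\lambda,\qquad\chi_\lambda(n_I)=\zeta^{n_I}e^{i\lambda(\sum_In_jB_j)} .$$
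For given $I$ and $\lambda$, the $\chi_\lambda$ are distinct unitary characters. The $\rho_{I,\chi}$ are smooth in $\lambda$, polynomial in $n_I$, and exponentially decreasing in $n^I$.

Given $0\ne y\in\mathbb N^k$, call a term \emph{$y$-stationary} if $y\in\mathbb N^I$ and $\sum y_jB_j\perp\ff$. Consider $g(n+ly)$ as $l\to\infty$. It tends to $0$, and so do the terms that are not $y$-stationary. The stationary terms add up to an exponential polynomial in $l$ with unitary exponents, which must therefore vanish. This holds for all $n$ and $z$, and different terms are linearly independent as functions of $n$. So each stationary term is zero.

For a term that is not stationary for any $y$, the restriction of $\sum_In_jB_j$ to $\ff$ has norm $\gg|n_I|$, because $\ff$ and the $B_j$ are rational. Such a term decreases rapidly, by integration by parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
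Suppose that the isometry is not onto. By Lemma \ref{generic}, there are $f$, $z_0$ and $\Psi$ as in Lemma \ref{decay}. Choose $K$ such that $z_0\Theta\in\cI_K$ for every tempered bi-$H$-invariant $\Theta$. For $\Theta\in\cI_K$, Lemma \ref{germ} expresses $\pair{\Theta,\Psi}_\el$ as a sum over the elliptic cells of series
$$\sum_{i,a}b_{i,a}\Theta(f_{i,a}),\qquad|b_{i,a}|\ll\delta_P(a)^{-1/2}\|a\|^{-N}\quad\text{for all }N,$$
with $b_{i,a}$ independent of $\Theta$. The $f_{i,a}$ are uniformly smooth, are $O(\delta_P(a))$, and are supported in $\Omega a\Omega$ for a fixed compact set $\Omega$. So $\sum b_{i,a}f_{i,a}$ converges in $\cC(G)$. We obtain $f_\Psi\in z_0\cC(G)$ such that
$$\pair{\Theta,f_\Psi}=\pair{z_0\Theta,\Psi}_\el$$
for every tempered bi-$H$-invariant $\Theta$.

Take $\Theta=O(f')$, where $f'$ is smooth and has compact support in the regular set. Then $\pair{\Theta,mf_\Psi}=\pair{m\Theta,\Psi}_\el$. If $f'\in\cD$, this equals $\pair{O(f'),m\Psi}_\el=0$. If $f'$ vanishes on $G_\el$, then so does $m\Theta$, because the elements of $m\cD$ have zero nonelliptic orbital integrals. Hence $O(mf_\Psi)=0$ almost everywhere.

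By Lemmas \ref{descent} and \ref{germ}, it follows that $\pair{\Theta,mf_\Psi}=\pair{z_0\Theta,mf_\Psi}=0$ for every tempered bi-$H$-invariant $\Theta$. By Lemma \ref{torsion}, every such $\Theta$ kills $f_\Psi$. For $\Theta=O(f)$ this says that $\pair{O(f),\Psi}_\el=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The formula is Theorem \ref{main}(1) for $\xi$ supported at the isolated point $\tau$. Suppose that a tempered spherical character lies in $L^2(\cY)$. By part (2) of the theorem it corresponds to an $L^2$ section of $\cE$. By part (1) this section has finite support, so it is supported at isolated points.

(2) If $Z_1+Z_2\ne\fa_M^*$, then $\fb_1$ and $\fb_2$ have a common ray. By Lemma \ref{closed} and \eqref{cusp}, the corresponding component of $\phi_e$ vanishes on $G_\el$. Also $\phi_{se}=\phi_e$ for $s\in W_\sigma$. This proves that the condition is sufficient, and Theorem \ref{main}(1) shows that it is necessary.
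\end{proof}

\end{document}
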